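\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Matrix inversion and the Cremona action]{Matrix inversion and the Cremona action: Degree complexity and density of surface automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Birational Mappings; Cremona Action; Degree Complexity; Matrix Inversion; Rational Surface Automorphisms.}
\subjclass[2020]{37F80, 14E07, 14J50, 32H50.}

\begin{abstract}
For $k,l\geq 3$, a $k\times l$ matrix taken up to scaling of rows and columns is a configuration of $n=k+l$ points in $\mathbb{P}^{k-1}$. The entrywise inverse $J$ and the permutations of the points generate Coble's Cremona action of a Weyl group $W$, and the matrix inversion map $K=I\circ J$ of statistical mechanics is one of its elements. We prove that the degree complexity of every $w\in W$ is the square of the spectral radius of $w$. We then study configurations in the plane. For every $n\geq 10$, the $n$-tuples whose blowup has an automorphism of positive entropy with no periodic curve are dense in $(\mathbb{P}^2)^n$ for the Euclidean topology. For every $n\geq 11$, a generic orbit of the Cremona action is dense.
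\end{abstract}
\maketitle

\section{Introduction}

Fix $k,l\geq 3$ and put $n=k+l$. Let $P$ be the space of $n$-tuples of points of $\mathbb{P}^{k-1}(\mathbb{C})$, no $k$ of them on a hyperplane, modulo projective transformations. Such a configuration is given by the columns of $(1_k\,|\,x)$, where $x$ is a $k\times l$ matrix with no vanishing minor, determined up to scaling of its rows and columns. Normalizing the first row and column to consist of ones makes $P$ an open subset of $\mathbb{C}^{(k-1)(l-1)}$. Degrees of maps refer to these coordinates.

Let $V$ be the lattice with orthogonal basis $h,e_1,\ldots,e_n$, where $h\cdot h=k-2$ and $e_i\cdot e_i=-1$. Let $Q\subset V$ be generated by $\alpha_0=h-e_1-\cdots-e_k$ and the $e_i-e_j$. The Weyl group $W$ is generated by the permutations of the $e_i$ and the reflection $s_0(v)=v+(v\cdot\alpha_0)\alpha_0$. Coble showed that $W$ acts birationally on $P$: permutations reorder the points, and $s_0$ acts by the entrywise inverse $J(x)=(1/x_{i,j})$. This is the \emph{Cremona action} (see \cite{coble} and \cite[Chapter VI]{dolgachev-ortland}). The degree complexity of $w\in W$ is
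\begin{equation}
\delta(w)=\lim_{r\to\infty}(\deg w^r)^{1/r}.
\end{equation}

When $k=l=q$, the matrix inverse $I$ is the permutation $\sigma$ that exchanges $i$ and $q+i$ for all $i\leq q$. So the map $K=I\circ J$, a symmetry of lattice models in statistical mechanics, is the element $\sigma s_0$ of $W$. Its degree complexity on cyclic matrices was found in \cite{bellon-viallet}. Angl\`es d'Auriac, Maillard and Viallet \cite{amv} conjectured that general and symmetric matrices give the same value, and this was proved by Bedford and Truong \cite{bedford-truong} and by Truong \cite{truong}, respectively. Our first result treats the whole group. We write $\|w\|$ for the norm of $w$ as an operator on $Q\otimes\mathbb{R}$, and $\rho(w)$ for its spectral radius. The symbol $\asymp$ means that the ratio of the two sides lies between positive constants depending only on $k$ and $l$.

\begin{theorem}\label{TheoremDegree}
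a) For all $w\in W$ we have $\deg w\asymp\|w\|^2$. In particular $\delta(w)=\rho(w)^2$.

b) Let $k=l$, and let $W_{\mathcal S}$ be generated by $s_0$ and the permutations that commute with $\sigma$. Every $w\in W_{\mathcal S}$ preserves the subvariety $\mathcal S\subset P$ of symmetric matrices, and $\delta(w|\mathcal S)=\rho(w)^2$.
\end{theorem}

The results of \cite{bedford-truong} and \cite{truong} are the case $w=\sigma s_0$; see Remark \ref{RemarkK}.

The next question is what the orbits of this action look like. We take it up for $k=3$, where it is a question about rational surfaces. Let $X_p$ be the blowup of $\mathbb{P}^2$ at $p=(p_1,\ldots,p_n)$. Orbits of $W$ correspond to isomorphism classes of the surfaces $X_p$, and a fixed point of $w$ gives an automorphism of entropy $\log\rho(w)$. Positive entropy requires $n\geq10$, and then a very general $X_p$ has no nontrivial automorphism \cite{hirschowitz}. The finite orbits of $W$ were classified by Cantat and Dolgachev \cite{cantat-dolgachev}.

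Automorphisms of positive entropy have been constructed in \cite{coble}, \cite{bedford-kim1}, \cite{mcmullen}, \cite{bedford-kim3} and \cite{uehara}, among other places, mostly by placing the points on an invariant curve. McMullen asked whether there is always a pluri-anticanonical curve. Bedford and Kim \cite{bedford-kim2} answered this with an example that has no periodic curve, and Lesieutre \cite{lesieutre} found a family of such examples with $n=12$. We show that such surfaces occur arbitrarily close to every configuration. Here and below, topological terms refer to the Euclidean topology unless the Zariski topology is named.

\begin{theorem}\label{TheoremAutomorphisms}
Let $n\geq10$. There is a dense set of $p\in(\mathbb{P}^2)^n$ for which $X_p$ has an automorphism of positive entropy with no periodic curve, and $\operatorname{Aut}(X_p)$ contains a non-abelian free group.
\end{theorem}

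\begin{theorem}\label{TheoremOrbits}
Let $k=3$ and $n\geq11$. For all $p$ in a dense $G_\delta$ subset of $P$, the orbit $Wp$ is well defined and dense in $P$. Thus every blowup of $\mathbb{P}^2$ at $n$ distinct points is a limit of surfaces isomorphic to the single surface $X_p$.
\end{theorem}

The bound on $n$ in Theorem \ref{TheoremAutomorphisms} is sharp. As far as we know, not even Zariski density of the surfaces with positive entropy had been established. Theorem \ref{TheoremOrbits} is a topological analogue, for rational surfaces, of Verbitsky's theorem on ergodic complex structures \cite{verbitsky}. It fails for $n\leq9$: either $W$ is finite, or the $j$-invariant of the cubic through the nine points is preserved. We do not know whether it holds for $n=10$.

We now compare the proofs with earlier ones. In \cite{bedford-truong} and \cite{truong}, blowups are chosen to follow the singular orbits of one map. We use instead a set of divisors that is permuted by all of $W$, and identify its class group with $\Sym^2Q$. For del Pezzo surfaces, where $W$ is finite, this symmetric square appears in the work of Hacking, Keel and Tevelev \cite{hkt}.

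For Theorems \ref{TheoremAutomorphisms} and \ref{TheoremOrbits} we use translations along two Halphen pencils. Blowing up periodic points so that an automorphism lifts is a familiar device \cite{harbourne}, and Lesieutre combined three Bertini involutions in this way. Two elliptic fibrations were used by Cantat \cite{cantat} to produce dense orbits on K3 surfaces, and Betti maps are a standard tool for finding torsion values \cite{acz}. Our main task is to show that the torsion conditions for the two pencils are independent. We check this at configurations lying on a cubic, where $W$ acts linearly. We then move one pencil by an element of $W$, keeping the independence, until the pencils have no component in common.

Section 2 collects basic facts, and Section 3 proves Theorem \ref{TheoremDegree}. Section 4 constructs the Halphen hypersurfaces and their Betti maps, and Section 5 proves the independence statements. Section 6 completes the proofs of Theorems \ref{TheoremAutomorphisms} and \ref{TheoremOrbits}.

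\section{Basic properties of the Cremona action}

A permutation $s$ acts by $s(e_i)=e_{s(i)}$ and $s(p)_{s(i)}=p_i$. The elements of $W\alpha_0$ are the \emph{roots}. The \emph{elementary} roots are $\pm(e_i-e_j)$ and $\pm(h-e_M)$, where $M$ is a set of $k$ indices and $e_M=\sum_{i\in M}e_i$. A word in $s_0$ and permutations is \emph{regular} at $p\in P$ if all the successive images of $p$ lie in $P$. It is then a local biholomorphism at $p$. We use the same letter for a word and for the element of $W$ that it represents.

Let $E=\mathbb{C}/(\mathbb{Z}+\tau\mathbb{Z})$, and let $\chi\in\Hom(Q,E)$ vanish on no elementary root. Extend $\chi$ to $V$, embed $E$ in $\mathbb{P}^{k-1}$ by the divisors of degree $k$ with sum $\chi(h)$, and put $p_i=\chi(e_i)$. Changing the extension amounts to a translation of $E$, so we obtain a well-defined point $\phi(\chi)\in P$.

When $k=3$ we identify $\operatorname{Pic}(X_p)$ with $V$. The \emph{saturation} of a set $U\subset P$ is the set of $p\in P$ such that $X_p\cong X_{p'}$ for some $p'\in U$. A set is \emph{saturated} if it equals its saturation. The following facts are well known; see \cite{kmnoy} and \cite{mcmullen} for a).

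\begin{proposition}\label{PropositionBasic}
a) For every word $w$ there is a finite set of roots such that, if $\chi$ vanishes on none of them, then $w$ is regular at $\phi(\chi)$ and $w(\phi(\chi))=\phi(\chi\circ w^{-1})$.

b) Let $k=3$. If $w$ is regular at $p$, there is an isomorphism $X_p\to X_{w(p)}$ inducing $w$ on $V$. If all words are regular at $p$, the saturation of $\{p\}$ is $Wp$.

c) Let $k=3$. The saturation of an open set is open, and the closure of a saturated set is saturated.
\end{proposition}

\begin{proof}
a) The formula is clear for permutations. Lift $\chi$ to $\mathbb{C}$, and let $\theta$ be the odd theta function of $E$. For $i\leq k$, the hyperplane through the $p_a$ with $a\leq k$, $a\neq i$, meets $E$ again at $\chi(\alpha_0+e_i)$. Hence, up to scaling, the matrix of $\phi(\chi)$ is
\begin{equation}\label{EquationTheta}
x_{i,j}=\frac{\theta(\chi(\alpha_0+e_i-e_{k+j}))}{\theta(\chi(e_i-e_{k+j}))}.
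\end{equation}
The reflection $s_0$ exchanges the two roots in this formula, so $J(\phi(\chi))=\phi(\chi\circ s_0)$. The claim follows by induction on the length of the word.

b) For $s_0$, the isomorphism is the lift of the quadratic transformation centered at $p_1,p_2,p_3$. By the theorem of Kantor and Nagata \cite{nagata}, every isomorphism $X_p\to X_{p'}$ induces some $w\in W$. If $w$ is regular at $p$, we get an isomorphism $X_{w(p)}\to X_{p'}$ that is the identity on $V$. It descends to a projective transformation, so $p'=w(p)$.

c) The Kodaira--Spencer map $\bigoplus_iT_{p_i}\mathbb{P}^2\to H^1(X_p,T_{X_p})$ is onto, because $H^1(\mathbb{P}^2,T_{\mathbb{P}^2})=0$. By the completeness theorem \cite{kodaira-spencer}, every small deformation of $X_p$ is a blowup at a nearby configuration. This gives the first claim. If $U$ is saturated, the saturation of $P\setminus\overline U$ is open and disjoint from $U$, so it equals $P\setminus\overline U$.
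\end{proof}

\section{The degree complexity of $w$}

Let $Y=(\mathbb{P}^{k-1})^n$. We regard rational functions on $P$ as $PGL_k$-invariant functions on $Y$, and write $[M]$ for the determinant of the $p_i$ with $i\in M$. Let $\mathcal V$ be the set consisting of the $PGL_k$-invariant irreducible hypersurfaces of $Y$ and the diagonals $\{p_i=p_j\}$. For $D\in\mathcal V$, let $\ord_Df$ be the multiplicity of the numerator of $f$ at a general point of $D$, minus that of the denominator. Elementary roots label some of the elements of $\mathcal V$:
$$D_{\pm(e_i-e_j)}=\{p_i=p_j\},\qquad D_{\pm(h-e_M)}=\{[M]=0\}.$$
Let $R_0$ consist of $\alpha_0$, all the roots $e_i-e_j$, and the roots $\alpha_0+e_i-e_{k+j}$ with $i\leq k$.

\begin{lemma}\label{LemmaJ}
The map $J$ induces an involution of $\mathcal V$ such that $\ord_{J(D)}f=\ord_D(f\circ J)$ for all $f\in\mathbb{C}(P)^*$. For $\alpha\in R_0$ we have $J(D_\alpha)=D_{s_0\alpha}$.
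\end{lemma}

\begin{proof}
Let $\mathbb{T}\supset P$ be the torus of matrices with nonzero entries, modulo scaling. Then $PGL_k\times\mathbb{T}$ is an open subset of $Y$. The irreducible hypersurfaces of $\mathbb{T}$ are those of $P$ and the zero sets of the minors of size at least $2$. They correspond to the elements of $\mathcal V$ other than the $D_\alpha$ with $\alpha\in R_0$, and they are permuted by $J$, which is an automorphism of $\mathbb{T}$.

For $\alpha\in R_0$ we compute $\ord_{D_\alpha}f$ as the order of $f$ at $t=0$ along an arc, in which all data not mentioned are general and independent of $t$.

1) For $\alpha=\alpha_0+e_i-e_{k+j}$ the arc is $x_{i,j}=t$.

2) For $\alpha=e_i-e_{k+j}$ with $i\leq k$, take $p_{k+j}=p_i+tv$, with $v$ in the span of the other $k-1$ basis vectors. After scaling the $j$-th column, the arc is $x_{i,j}=1/t$.

3) For $\alpha=e_{k+i}-e_{k+j}$, the columns $i$ and $j$ of $x$ have the form $b+ta$ and $b$.

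4) For $\alpha=e_i-e_j$ with $i,j\leq k$, take $p_j=p_i+tv$. Since
$$ap_i+bv=-t^{-1}(b-ta)p_i+t^{-1}bp_j,$$
the rows $i$ and $j$ have the form $b-ta$ and $b$ after scaling.

5) For $\alpha=\alpha_0$, take $p_k=p_1+\cdots+p_{k-1}+tv$. In the same way, the rows have the form $b-ta_1,\ldots,b-ta_{k-1},b$.

The map $J$ exchanges 1) and 2). In 3), 4) and 5), $\ord_{D_\alpha}$ is the multiplicity along the set of matrices with two given columns proportional, with two given rows proportional, or of rank one, respectively. These sets are subtori of $(\mathbb{C}^*)^{kl}$, so $J$ preserves them. In all five cases this agrees with the action of $s_0$ on $\pm\alpha$.
\end{proof}

Permutations also act on $\mathcal V$, and so every word does. Put $\operatorname{div}f=\sum_D(\ord_Df)D$. Let $Cl$ be the $\mathbb{Q}$-vector space with basis $\mathcal V$, modulo the span of all $\operatorname{div}f$. In this section $\alpha^2$ denotes a square in the symmetric algebra of $Q_{\mathbb{Q}}=Q\otimes\mathbb{Q}$, and $d(\alpha)$ denotes the coefficient of $h$ in $\alpha$.

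\begin{proposition}\label{PropositionClassGroup}
There is an isomorphism $\cl:Cl\to\Sym^2Q_{\mathbb{Q}}$ that commutes with the action of every word, and $\cl(D_\alpha)=\alpha^2$ for every elementary root $\alpha$.
\end{proposition}

\begin{proof}
The vectors $\xi_i=h/k-e_i$ form a basis of $Q_{\mathbb{Q}}$, so the $\xi_i^2$ and $(\xi_i-\xi_j)^2$ form a basis of $\Sym^2Q_{\mathbb{Q}}$. Put $\cl\{p_i=p_j\}=(\xi_i-\xi_j)^2$. If the hypersurface $\{F=0\}\in\mathcal V$ has degree $d_i$ in $p_i$ and multiplicity $\mu_{i,j}$ along $\{p_i=p_j\}$, put
\begin{equation}\label{EquationClass}
\cl\{F=0\}=k\sum_id_i\xi_i^2-\sum_{i<j}\mu_{i,j}(\xi_i-\xi_j)^2.
\end{equation}
For $F=[M]$ this equals $(\sum_{i\in M}\xi_i)^2=(h-e_M)^2$.

Consider an integral combination of elements of $\mathcal V$, in which $\{F=0\}$ has coefficient $n_F$. Its class is zero if and only if $f=\prod F^{n_F}$ has degree zero in each $p_i$ and the coefficient of each diagonal is the order of $f$ there. Each $F$ is $SL_k$-invariant, so this says exactly that the combination is $\operatorname{div}f$ for some $f\in\mathbb{C}(P)^*$. Thus $\cl$ is well defined and injective.

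The $(e_i-e_j)^2$ span $\Sym^2(\ker d)$. Modulo this space, the squares of the other elements of $R_0$ give $\alpha_0^2$ and the products $\alpha_0(e_i-e_{k+j})$. Hence the $\alpha^2$ with $\alpha\in R_0$ span $\Sym^2Q_{\mathbb{Q}}$. So $\cl$ is onto, and the corresponding $D_\alpha$ span $Cl$. By Lemma \ref{LemmaJ}, $\cl$ commutes with $s_0$. It clearly commutes with permutations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremDegree}]
a) For $f\in\mathbb{C}(P)^*$, let $(f)_\infty$ be the polar part of $\operatorname{div}f$, and let $|f|$ be the total degree of the denominator of $f$ on $Y$. By (\ref{EquationClass}), $|f|$ is the value on $\cl(f)_\infty$ of the linear form $\alpha^2\mapsto k\,d(\alpha)^2$. Since words permute $\mathcal V$, we have $(f\circ w)_\infty=w^{-1}(f)_\infty$.

We apply this to a cross-ratio
$$f=\frac{[L,a,b]\,[L,a',b']}{[L,a,a']\,[L,b,b']},\qquad |L|=k-2.$$
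Its polar part is the sum of the $D_\alpha$ for the four roots $h-e_L-e_a-e_{a'}$, $h-e_L-e_b-e_{b'}$, $e_a-e_{a'}$ and $e_b-e_{b'}$. Proposition \ref{PropositionClassGroup} gives the exact formula
\begin{equation}\label{EquationExact}
|f\circ w|=k\sum_\alpha d(w^{-1}\alpha)^2,
\end{equation}
the sum being over these four roots.

The affine coordinates of $P$ are cross-ratios, up to sign. For any function $g$, the number $|g|$ is comparable to the degree of $g$ in these coordinates, as one sees by restriction in one direction and substitution in the other. Hence $\deg w\asymp\sum_f|f\circ w|$, summed over all cross-ratios. Every elementary root occurs, up to sign, in some sum (\ref{EquationExact}), and these roots span $Q$. Therefore
$$\deg w\asymp\|d\circ w^{-1}\|^2.$$

The forms $d\circ u$, $u\in W$, span the dual of $Q_{\mathbb{Q}}$. Indeed, $d(s_0v)-d(v)=v\cdot\alpha_0$, so their span contains $v\mapsto v\cdot\alpha$ for every root $\alpha$; and $\ker d$ is negative definite and spanned by roots. Choose finitely many $u$ for which these forms span. Since $\deg(wu^{-1})\asymp\deg w$ for each of them, we get $\deg w\asymp\|w^{-1}\|^2$.

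Finally, $\|w^{-1}\|\asymp\|w\|$. If the form on $Q$ is nondegenerate, then $w^{-1}$ is the adjoint of $w$. Otherwise $W$ is an affine Weyl group, and a subgroup of finite index acts on $Q$ by operators $1+\epsilon$ with $\epsilon^2=0$.

b) Let $k=l=q$. The permutations commuting with $\sigma$ are generated by the simultaneous permutations of rows and columns and by the transposition $(1,q+1)$, which acts by
$$\begin{pmatrix}a&b^t\\ b&c\end{pmatrix}\longmapsto\begin{pmatrix}-1/a&b^t/a\\ b/a&c-bb^t/a\end{pmatrix}.$$
So $W_{\mathcal S}$ acts birationally on $\mathcal S$. In our coordinates $\mathcal S$ is open in a linear subspace, and hence $\delta(w|\mathcal S)\leq\delta(w)$.

For the other inequality, let $N\subset Q$ be generated by the vectors $e_i+e_{q+i}-e_j-e_{q+j}$. It is primitive, it contains no root, and $W_{\mathcal S}$ acts on it through a finite group. Let $A$ be the abelian variety $\Hom(Q/N,E)$, with a fixed polarization. For general $\chi\in A$, a given word is regular at $\phi(\chi)$, and $\phi(\chi)\in\mathcal S$ by (\ref{EquationTheta}).

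Put $y_{i,j}=e_i-e_{q+j}\in Q/N$. Then $\alpha_0,y_{1,1},\ldots,y_{q,q}$ form a basis of $(Q/N)\otimes\mathbb{Q}$, and $2y_{i,j}=y_{i,i}+y_{j,j}$. For $i\neq j$ let $f=x_{i,i}x_{j,j}/(x_{i,j}x_{j,i})$. The six vectors that appear when we substitute (\ref{EquationTheta}) in $f$ are pairwise non-proportional, so nothing cancels. By Proposition \ref{PropositionBasic} a), for $w\in W_{\mathcal S}$ the function $f\circ w\circ\phi$ on $A$ has poles along
$$\{\chi(w^{-1}y)=0\},\qquad y=y_{i,i},\ y_{j,j},\ \alpha_0+y_{i,j}.$$
The degree of this divisor is a positive definite quadratic form in $w^{-1}y$, and the vectors $y$ span $(Q/N)\otimes\mathbb{Q}$ as $i,j$ vary. On the other hand, $f\circ w|\mathcal S$ is regular at a general point of $\phi(A)$. So the polar divisor of its pullback has degree at most a constant times $\deg(w|\mathcal S)$. It follows that $\deg(w|\mathcal S)$ is at least a constant times the squared norm of $w^{-1}$ on $Q/N$. Applying this to the powers of $w$ gives $\delta(w|\mathcal S)\geq\rho(w^{-1})^2=\rho(w)^2$.
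\end{proof}

\begin{remark}\label{RemarkK}
{\rm Let $\alpha_0'=\sigma\alpha_0$. The element $K=\sigma s_0$ sends $\alpha_0$ to $-\alpha_0'$ and $\alpha_0'$ to $\alpha_0+(q-2)\alpha_0'$, and it has finite order modulo these two vectors. Hence $\rho(K)^2$ is the largest modulus of a root of $\lambda^2-(q^2-4q+2)\lambda+1$. Since $K^2$ commutes with the scaling of rows and columns, the product formula \cite{dinh-nguyen} shows that dividing by scalings does not change the degree complexity. This recovers the values found in \cite{bedford-truong} and \cite{truong}.}
\end{remark}

\section{Construction of the hypersurfaces $H^1$ and $H^2$}

From now on $k=3$ and $n\geq10$. We write $P_r$ and $Q_r$ for the space $P$ and the lattice $Q$ attached to $r$ points. Put
$$c_1=3h-e_1-\cdots-e_8-e_9,\qquad c_2=3h-e_1-\cdots-e_8-e_{10}.$$
These vectors are isotropic and orthogonal to $Q_8$, which is the negative definite $E_8$ lattice. We have $c_1\cdot c_2=1$, $Q_9=Q_8\oplus\mathbb{Z}c_1$ and $Q_{10}=Q_9\oplus\mathbb{Z}c_2$. The vectors of square $-2$ in $Q_9$ are the roots $\alpha+jc_1$, where $\alpha$ is a root of $Q_8$ and $j\in\mathbb{Z}$.

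If $F$ is a smooth curve of genus one, then $\operatorname{Pic}^0(F)=H^1(F,\mathbb{R})/H^1(F,\mathbb{Z})$. So a line bundle of degree zero has a \emph{Betti coordinate} in $\mathbb{R}^2$, defined up to $GL_2(\mathbb{Z})\ltimes\mathbb{Z}^2$. In a holomorphic family it can be chosen locally as a real-analytic function of the parameters. We call a vector \emph{totally irrational} if its entries, together with $1$, are linearly independent over $\mathbb{Q}$. The properties of Betti coordinates used below (being rational, totally irrational, or a submersion) do not depend on the local choices.

Consider the open set of $y\in P_9$ that lie on a unique cubic $C=C_y$, this cubic being smooth. Such a $y$ equals $\phi(\chi)$, where $\chi(\alpha)=\alpha|_C$ and $\chi(c_1)\neq0$, and $(\tau,\chi)$ are local holomorphic coordinates. For $m\geq2$, let $H_m$ be the set of those $y$ for which $\chi(c_1)$ has order $m$ and $\chi$ vanishes on no root. There are finitely many roots modulo $mc_1$, so $H_m$ is a smooth, locally closed algebraic hypersurface. It is irreducible, because we can always choose $\tau$ so that $\chi(c_1)=1/m$. For every $m_0$, the union of the $H_m$ with $m\geq m_0$ is dense in $P_9$.

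For $y\in H_m$, the surface $X_y$ is a Halphen surface \cite[Section 2]{cantat-dolgachev}. That is, $|mc_1|$ defines a relatively minimal genus one fibration $\pi_y:X_y\to\mathbb{P}^1$, whose only multiple fiber is $mC$. All fibers are irreducible, since a reducible fiber would contain a $(-2)$-curve disjoint from $C$, and $\chi$ would vanish on its class. For $a\in Q_8$, the translations by $a|_F$ on the smooth fibers $F$ extend to an automorphism $T_a$ of $X_y$. For a point $x$ on a smooth fiber $F$, let $\beta_a(y,x)$ be the Betti coordinate of $a|_F$.

\begin{lemma}\label{LemmaBetti}
Let $a\in Q_8$ be nonzero.

a) For each $y\in H_m$, the function $\beta_a(y,\cdot)$, viewed on the base $\mathbb{P}^1$, is a local diffeomorphism on a dense open set.

b) The function $\beta_a$ extends real-analytically to the pairs $(y,x)$ with $x\in C_y$. There it is the Betti coordinate of the pullback of $a|_C$ to an unramified cover $\widetilde C\to C$, and translation by this pullback covers $T_a|_C$. Locally on $\{x\in C_y\}$, it is a fixed invertible affine function of the Betti coordinate of $\chi(a)$.
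\end{lemma}

\begin{proof}
a) Write $a|_F$ locally as $\lambda=\beta'+\beta''\tau$ in $\mathbb{C}/(\mathbb{Z}+\tau\mathbb{Z})$, with $\lambda$ and $\tau$ holomorphic on the base. Then $d\beta'+\tau\,d\beta''=d\lambda-\beta''d\tau$ is complex linear, so $\beta_a=(\beta',\beta'')$ has rank $0$ or $2$ at each point. By analyticity it suffices to show that $\beta_a$ is not locally constant.

If it were, the monodromy would fix $a|_F$. If $a|_F$ has infinite order, the monodromy then fixes a closed subgroup of positive dimension pointwise, and hence fixes a nonzero vector of $H^1(F,\mathbb{R})$. By the invariant cycle theorem \cite[4.1.1]{deligne}, every invariant vector is the restriction of a class in $H^1(X_y,\mathbb{R})=0$, a contradiction. If $a|_F$ has finite order, a multiple of $a$ is trivial on all smooth fibers, so it is a combination of components of fibers. These are all multiples of $c_1$, which contradicts $a\cdot a<0$.

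b) The spaces $H^0(X_y,mc_1)$ have constant dimension $2$. So, locally in $y$, the fibrations are given near the curves $C_y$ by a holomorphic function $t(y,x)$ that vanishes to order exactly $m$ along them. The normalization of $\{\zeta^m=t\}$ is an unramified $m$-sheeted cover of $\{|t|<\varepsilon\}$, and on it $(y,\zeta)$ is a proper submersion. A fiber with $\zeta\neq0$ maps isomorphically onto a fiber of $\pi_y$. The fiber with $\zeta=0$ is therefore connected, and it is an unramified cover $\widetilde C$ of $C$.

The Betti coordinate of the pullback of $a$ to this smooth family is real-analytic in $(y,\zeta)$. It gives the extension, because the cover is a local biholomorphism. The fiberwise translation covers $T_a$ for $\zeta\neq0$, and so also for $\zeta=0$. The last claim holds because $H^1(C,\mathbb{R})\to H^1(\widetilde C,\mathbb{R})$ is a locally constant isomorphism.
\end{proof}

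Fix linearly independent $a_1,a_2\in Q_8$, and let $m_1\neq m_2$ be integers $\geq2$. Let $H^1\subset P_n$ be the set of $p$ such that $y=(p_1,\ldots,p_9)\in H_{m_1}$ and each of the other points lies on a smooth fiber of $\pi_y$ or on $C_y$. It is a smooth irreducible hypersurface, and it carries the locally defined real-analytic map
$$B_1(p)=\big(\beta_{a_1}(y,p_{10}),\ldots,\beta_{a_1}(y,p_n)\big)\in\mathbb{R}^{2(n-9)}.$$
The \emph{leaf} of $H^1$ through $p$ consists of the configurations in $P_n$ obtained by keeping $y$ and moving each of the other points along its fiber. The leaves are the fibers of the algebraic map
$$\Pi(p)=\big(y,\pi_y(p_{10}),\ldots,\pi_y(p_n)\big).$$
We define $H^2$, $B_2$ and the leaves of $H^2$ in the same way, using $m_2$ and $a_2$ and exchanging the roles of $p_9$ and $p_{10}$.

\begin{lemma}\label{LemmaLeaves}
a) If $B_i(p)$ is rational, a power of $T_{a_i}$ lifts to an automorphism of $X_p$.

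b) The points $p$ at which $B_i(p)$ is totally irrational are dense in $H^i$. If a saturated set is open or closed and meets the leaf through such a point, then it contains this leaf.
\end{lemma}

\begin{proof}
In a), a power of $T_{a_i}$ fixes the $n-9$ remaining points. The density in b) follows from Lemma \ref{LemmaBetti} a). At a totally irrational point, Kronecker's theorem shows that every orbit of $T_{a_i}$ on the product of the $n-9$ fibers is dense. The leaf is an open subset of this product, and two of its points in the same orbit have isomorphic blowups. This proves the claim for open sets. For closed sets, pass to the complement.
\end{proof}

\section{The rank of the Betti map}

For a word $w$, let $Z_w$ be the set of $p\in H^1$ such that $w$ is regular at $p$ and $w(p)\in H^2$. On $Z_w$ we have the locally defined map
$$B_w=(B_1,B_2\circ w)$$
with values in $\mathbb{R}^{4(n-9)}$. For the empty word we write $Z=H^1\cap H^2$ and $B$. If $B_w$ is a submersion at one smooth point of an irreducible component of $Z_w$, then by analyticity it is a submersion on a dense open subset of that component.

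\begin{proposition}\label{PropositionRank}
a) The hypersurfaces $H^1$ and $H^2$ meet transversally, and the union of the sets $Z$ over all $m_1\neq m_2$ is dense in $P_n$.

b) The map $B$ is a submersion on a dense open subset of $Z$.
\end{proposition}

\begin{proof}
Let $C_1$ and $C_2$ be the cubics through the two sets of nine points. Moving $p_9$ along $C_1$ translates $c_1|_{C_1}$ and leaves the second set unchanged, and likewise for $p_{10}$ on $C_2$. This gives transversality.

Suppose first that $n=10$. Let $\mathcal B$ be the variety of all $(p_1,\ldots,p_8;C_1,C_2)$, where $C_1$ and $C_2$ are smooth cubics, possibly equal, through a configuration in $P_8$. It is open in a $\mathbb{P}^1\times\mathbb{P}^1$-bundle over an open subset of $P_8$, so it is smooth and irreducible. The choices of $p_9\in C_1$ and $p_{10}\in C_2$ for which $c_i|_{C_i}$ has order $m_i$ form a finite unramified cover $\widehat Z\to\mathcal B$, and $Z$ is a Zariski open subset of $\widehat Z$.

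Every component of $\widehat Z$ maps onto $\mathcal B$. So it contains a point with $C_1=C_2$ at which the restriction map $\chi:Q_{10}\to\operatorname{Pic}^0(C_1)$ is injective on $Q_8$. The kernel of $\chi$ then lies in $\mathbb{Z}c_1+\mathbb{Z}c_2$. The only roots there are $\pm(c_1-c_2)$, and $\chi$ does not vanish on them since $m_1\neq m_2$. Hence this point lies in $Z$, and $Z$ is dense in $\widehat Z$. A general configuration can be moved into some $\widehat Z$ by sliding $p_9$ and $p_{10}$ slightly along their cubics. This proves a).

At the point just found, vary $\chi$ on $Q_8$ while keeping $\tau$, $\chi(c_1)$ and $\chi(c_2)$ fixed. We stay in $Z$, and by Lemma \ref{LemmaBetti} b), $B$ is an invertible affine function of the Betti coordinates of $\chi(a_1)$ and $\chi(a_2)$. These vary freely, so $B$ is a submersion at this point. This proves b).

For $n>10$, the set $Z$ is obtained by adjoining $n-10$ general points to a configuration of the kind just considered, and a) follows. Let $\pi_1,\pi_2$ be the two pencils. Since $c_1\cdot c_2\neq0$, the map
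\begin{equation}\label{EquationTwoPencils}
(\pi_1,\pi_2):\mathbb{P}^2\dashrightarrow\mathbb{P}^1\times\mathbb{P}^1
\end{equation}
is dominant. For $j>10$, only four entries of $B$ depend on $p_j$. By (\ref{EquationTwoPencils}) and Lemma \ref{LemmaBetti} a), they form a local diffeomorphism in $p_j$ on a dense open set. The differential of $B$ is block triangular, so b) follows from the case $n=10$.
\end{proof}

For $n>10$, the exceptional curves over $p_{11},\ldots,p_n$ lie in fibers of both pencils. The next proposition removes these common curves.

\begin{proposition}\label{PropositionTwist}
For every sufficiently large $m_1$ there are an integer $m_2$, a word $w$ and an irreducible component $Z'$ of $Z_w$ with the following properties.

i) The class $c'=w^{-1}c_2$ is orthogonal to none of $c_1$, $e_j$, $m_1c_1-e_j$ $(10\leq j\leq n)$.

ii) The map $B_w$ is a submersion on a dense open subset of $Z'$.

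iii) The image $\Pi(Z')$ contains a dense Zariski open subset of $\Pi(H^1)$.
\end{proposition}

\begin{proof}
We will find $w$ satisfying i), and a point $z=\phi(\chi)\in Z_w$ at which $H^1$ and $w^{-1}H^2$ are transversal, such that the component $Z'$ through $z$ satisfies ii). We check iii) at the end. For $n=10$ we take $m_2=m_1+1$, the empty word, and the point found in the proof of Proposition \ref{PropositionRank}. In Steps 1 to 3 we assume $n\geq11$.

\emph{Step 1: a unipotent element.} There is $u\in W$ such that $\eta=uc_1=\mu_0h-\sum_{i\geq1}\mu_ie_i$ has all $\mu_i>0$. Indeed, suppose that a vector in $Wc_1$ has $\mu_1,\ldots,\mu_r>0$ and $\mu_{r+1}=\cdots=\mu_n=0$, where $9\leq r<n$. Since $\sum_{i\geq1}\mu_i=3\mu_0$, there are distinct $i,j\in\{1,\ldots,r\}$ with $\mu_i+\mu_j<\mu_0$. The reflection in $h-e_i-e_j-e_{r+1}$ then increases $\mu_i$, $\mu_j$ and $\mu_{r+1}$, and we conclude by induction.

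Two non-proportional isotropic vectors of $V$ are never orthogonal, so $\eta\cdot c_1$ and $\eta\cdot c_2$ are nonzero. As $\mu_{11}\neq0$, the vectors $\alpha,c_1,c_2,\eta$ are linearly independent for each root $\alpha$ of $Q_8$. Choose a primitive vector $\gamma\in uQ_8$, not a root, outside the finitely many four-dimensional spaces that they span. The formula
\begin{equation}\label{EquationUnipotent}
g^r(v)=v-r(v\cdot\eta)\gamma+\Big(r\,(v\cdot\gamma)-\frac{r^2}{2}(\gamma\cdot\gamma)(v\cdot\eta)\Big)\eta,\qquad r\in\mathbb{Z},
\end{equation}
defines the powers of an element $g\in W$. Indeed, the expression for $r=1$ defines a homomorphism on $uQ_8$, and for a root $\gamma$ it is the product of the reflections in $\gamma$ and $\gamma+\eta$. Fix a word representing $g$.

\emph{Step 2: a fixed point of $g$ in $Z$.} The lattice $\Lambda=\mathbb{Z}\gamma+\mathbb{Z}\eta$ is primitive in $Q$ and contains no root. Fix $E$ and let $A=\Hom(Q/\Lambda,E)$. By (\ref{EquationUnipotent}) and Proposition \ref{PropositionBasic} a), there is a dense Zariski open set $A^\circ\subset A$ such that $g$ is regular at $\phi(\chi)$ and fixes it for all $\chi\in A^\circ$.

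The map $\chi\mapsto(\chi(c_1),\chi(c_2))$ sends $A$ onto $E^2$. So for every large $m_1$, the image of $A^\circ$ contains a pair of torsion points of orders $m_1$ and $m_2$, for some $m_2>m_1$. We also require $m_1>\max\mu_j$. By the choice of $\gamma$, for each root $\alpha$ of $Q_8$ the function $\chi(\alpha)$ is nonconstant on every component of the fiber over this pair. Choose $\chi\in A^\circ$ in this fiber so that none of these $\chi(\alpha)$ is torsion. Then $z=\phi(\chi)$ lies in $Z$, and every positive power of $g$ is regular at $z$ and fixes $z$.

\emph{Step 3: jets at $z$.} Choose holomorphic equations $b_i$ for $H^i$ near $z$, and extend $B_i$ real-analytically to a neighborhood of $z$ in $P_n$. For a germ $\psi$ of biholomorphism of $(P_n,z)$, let $\omega_\psi$ be the wedge product of the differentials of all real components of
$$b_1,\quad b_2\circ\psi,\quad B_1,\quad B_2\circ\psi.$$
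At a point of $Z_\psi=\{b_1=b_2\circ\psi=0\}$, the form $\omega_\psi$ is nonzero exactly when the two equations are transversal and $(B_1,B_2\circ\psi)$ is a submersion on $Z_\psi$. Call $\psi$ \emph{$\nu$-good} if the two equations are transversal at $z$ and some coefficient of $\omega_\psi$, restricted to $Z_\psi$, has a nonzero $\nu$-jet at $z$. By Proposition \ref{PropositionRank} and analyticity, the identity is $\nu$-good for some $\nu$.

Being $\nu$-good depends only on the $(\nu+1)$-jet of $\psi$. It is a Zariski open condition in the group $G$ of these jets, viewed as a real algebraic group. To see this, work in the finite-dimensional algebra of $\nu$-jets of real functions at $z$. Transversality is an open condition, and under it the ideal generated by the real components of $b_1$ and $b_2\circ\psi$ has constant dimension. The remaining requirement is that adjoining the coefficients of $\omega_\psi$ increases this dimension. This is a lower bound on the rank of a matrix that depends polynomially on the jet of $\psi$.

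For every $r_0\geq1$, the Zariski closure of $\{g^r:r\geq r_0\}$ in $G$ is a closed subsemigroup. Hence it is a subgroup, and it contains the identity. Therefore $g^r$ is $\nu$-good for infinitely many $r>0$. For such $r$ and $w=g^r$, the variety $Z_w$ is smooth at $z$, and its component $Z'$ through $z$ satisfies ii). By (\ref{EquationUnipotent}), $r^{-2}g^{-r}c_2$ tends to a nonzero multiple of $\eta$. Since $\eta$ is orthogonal to none of $c_1$, $e_j$, $m_1c_1-e_j$, property i) holds when $r$ is large.

\emph{Step 4: proof of iii).} Let $n\geq10$, and let $\zeta$ be as in the proof of Lemma \ref{LemmaBetti} b). Near $z$, the map $\widetilde\Pi=(y,\zeta(y,p_{10}),\ldots,\zeta(y,p_n))$ is a submersion on $H^1$, and $\Pi$ is obtained from it by taking $m_1$-th powers. The fiber of $\widetilde\Pi$ through $z$ consists of configurations on the cubic $C$ through $z$. By Proposition \ref{PropositionBasic} a), the equation of $w^{-1}H^2$ on this fiber is $c'|_C=\chi(c')$. Since $c'\cdot e_{10}\neq0$, this equation has nonzero derivative as $p_{10}$ moves along $C$. So $\widetilde\Pi|Z'$ is a submersion at $z$. The constructible set $\Pi(Z')$ therefore has an interior point, and iii) follows.
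\end{proof}

\section{Density of automorphisms and of orbits}

We use the following case of a theorem of Cantat and Dujardin \cite[Theorem D]{cantat-dujardin}. Let $\Gamma$ be a group of automorphisms of a complex projective surface. Suppose that $\Gamma$ preserves no curve, and that its image in the linear group of the N\'eron--Severi lattice contains a non-abelian free group. Then some element of $\Gamma$ has spectral radius greater than $1$ on this lattice and has no periodic curve. By the Gromov--Yomdin theorem, this element has positive entropy.

\begin{proof}[Proof of Theorem \ref{TheoremAutomorphisms}]
Let $\mathcal G\subset P_n$ be the set of configurations with the stated properties. It is saturated, and so is its closure. Take $m_1$ large, and let $w$ and $Z'$ be given by Proposition \ref{PropositionTwist}. By ii) and iii), there is a dense set of $p\in Z'$ for which $B_w(p)$ is rational and $p_{10},\ldots,p_n$ lie on distinct smooth fibers of the first pencil. We show that every such $p$ lies in $\mathcal G$.

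By Lemma \ref{LemmaLeaves} a), a power of $T_{a_1}$ lifts to an automorphism $f_1$ of $X_p$, and a power of $T_{a_2}$ lifts to an automorphism $f_2$ of $X_{w(p)}\cong X_p$. They preserve every fiber of the fibrations of $X_p$ with fiber classes $m_1c_1$ and $m_2c'$, respectively. By Lemma \ref{LemmaBetti} a), each $f_i$ acts on some smooth fiber as a translation of infinite order. So every irreducible periodic curve of $f_i$ lies in a fiber.

The isometry $f_i^*$ of $V$ has infinite order. Otherwise a power of $f_i$ would descend to a projective transformation fixing $p_1,\ldots,p_n$, and would be the identity. Thus $f_1^*$ and $f_2^*$ are parabolic isometries of the hyperbolic space of $V$. Their fixed points on the boundary are given by $c_1$ and $c'$, and are distinct by i). By the ping-pong lemma, large powers of them generate a non-abelian free group.

Suppose that $\Gamma=\langle f_1,f_2\rangle$ preserves a curve. Each of its components lies in a fiber of both fibrations. The first fibration forces the class of the component to be one of $c_1$, $m_1c_1$, $e_j$, $m_1c_1-e_j$ with $j\geq10$. The second forces it to be orthogonal to $c'$. This contradicts i). The theorem of Cantat and Dujardin now gives $p\in\mathcal G$.

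Hence $\overline{\mathcal G}$ contains $Z'$. By iii), it meets every leaf of $H^1$ over a dense Zariski open set. By Lemma \ref{LemmaLeaves} b), it contains the totally irrational ones among these leaves, and so it contains $H^1$. This holds for all large $m_1$, and the union of these hypersurfaces is dense. Therefore $\overline{\mathcal G}=P_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremOrbits}]
We first show that every nonempty saturated open set $U\subset P_n$ is dense. The set $U'=P_n\setminus\overline U$ is also open and saturated. We regard both as subsets of $(\mathbb{P}^2)^n$, and claim that a configuration in $U$ and a configuration in $U'$ cannot differ in only one point.

Suppose they do. Saturated sets are invariant under permutations, so we may assume that this point is the last one. There are then nonempty open sets $\Omega\subset(\mathbb{P}^2)^{n-1}$ and $O,O'\subset\mathbb{P}^2$ with
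$$\Omega\times O\subset U,\qquad\Omega\times O'\subset U'.$$
Since $n-1\geq10$, Proposition \ref{PropositionRank} applies to configurations of $n-1$ points. It gives $m_1,m_2$ and a point $z\in\Omega\cap Z$ at which $B(z)$ is totally irrational. Let $\pi_1,\pi_2$ be the two pencils of $z$. Let $G_i\subset\mathbb{P}^1$ be the set of smooth fibers $F$ of $\pi_i$ such that $B_i(z)$, followed by the Betti coordinate of $a_i|_F$, is totally irrational. By Lemma \ref{LemmaBetti} a), $G_i$ is dense.

The sets $\pi_1(O)$ and $\pi_2(O')$ are open, and the map (\ref{EquationTwoPencils}) is dominant. So there is a point $x\in\mathbb{P}^2$ with $(z,x)\in P_n$ and
$$\pi_1(x)\in G_1\cap\pi_1(O),\qquad\pi_2(x)\in G_2\cap\pi_2(O').$$
The leaf of $H^1$ through $(z,x)$ meets $U$, and the leaf of $H^2$ through $(z,x)$ meets $U'$. By Lemma \ref{LemmaLeaves} b), $(z,x)$ lies in both $U$ and $U'$. This contradiction proves the claim.

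Now suppose that the closure of $U$ in $(\mathbb{P}^2)^n$ contains a product $O_1\times\cdots\times O_n$ of nonempty open sets. The points of $U$ in this product have dense image in $\prod_{j\neq i}O_j$. By the claim, every configuration lying over this image is in the closure of $U$. So we may replace $O_i$ by $\mathbb{P}^2$. Doing this for $i=1,\ldots,n$ shows that $U$ is dense.

Finally, take a countable base of nonempty open subsets of $P_n$. Their saturations are open by Proposition \ref{PropositionBasic} c), and hence dense. Intersect them with the countably many dense open sets on which the words are regular. By Baire's theorem, the result is a dense $G_\delta$ set. For $p$ in this set, Proposition \ref{PropositionBasic} b) shows that $Wp$ meets every member of the base.
\end{proof}

\end{document}
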